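\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\title{\textbf{Symmetry and uniqueness of planar skyrmions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study energy minimisers among maps of prescribed degree from the plane to the sphere.
First, for a chiral magnet with easy-axis anisotropy and no applied field, we prove that the minimiser of unit charge is axisymmetric and unique up to translations, in the whole range of the Dzyaloshinskii--Moriya coupling in which it exists. In every higher charge $N$ the infimum is $N$ times as large and is not attained. The same holds with an applied field, in an explicit range containing that of Melcher's existence theorem.
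Second, we prove that the minimisers of unit charge in the baby Skyrme model are hedgehogs, for the standard potentials and all values of the couplings.
We end with some open problems.
\end{abstract}

\section{Introduction}

The aim of this paper is to prove that the basic soliton of two planar field theories has the rotational symmetry which is always attributed to it. In both theories the field is a map $m=(m',m_3):\R^2\to\Sph$ tending to the north pole $e_3$ at infinity. Its polar angle, charge density and charge are
\[
 \Theta=\arccos m_3,\qquad J=-m\cdot(\partial_1m\times\partial_2m),\qquad Q(m)=\frac1{4\pi}\int_{\R^2}J .
\]
We work in the class $\mathcal M$ of those $m\in H^1_{\rm loc}(\R^2;\Sph)$ for which $\nabla m\in L^2$ and $|\{\Theta>t\}|<\infty$ for every $t>0$. The sign of $J$ is chosen so that the \emph{hedgehog}
\begin{equation}\label{hedgehog}
 m_f(x)=\Big(\frac{x}{|x|}\sin f(|x|),\ \cos f(|x|)\Big),\qquad f(0)=\pi,\quad f(\infty)=0,
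\end{equation}
has charge one. The question is whether energy minimisers of charge one are of this form.

We begin with chiral magnets. For $m-e_3\in H^1(\R^2;\R^3)$ the energy is
\begin{equation}\label{energy}
 E(m)=\int_{\R^2}\Big(|\nabla m|^2-4\kappa\,m'\cdot\nabla m_3+2h(1-m_3)+\alpha(1-m_3^2)\Big).
\end{equation}
Here $\kappa>0$ is the Dzyaloshinskii--Moriya coupling, $h\ge0$ is the applied field and $\alpha\ge0$ is the anisotropy, with $h+\alpha>0$. Rotating $m'$ by a right angle turns the second term into $2\kappa\int(m-e_3)\cdot(\nabla\times m)$, so both the interfacial and the bulk interaction are covered. We set
\[
 \mathsf e_N=\inf\{E(m):\ m-e_3\in H^1,\ Q(m)=N\}.
\]

Skyrmions in this model were predicted in \cite{BY,BH} within the ansatz \eqref{hedgehog}. Without any ansatz, Melcher \cite{M} proved that $\mathsf e_1$ is attained if $\alpha=0$ and $\kappa^2\le h$. For weak coupling, Li and Melcher \cite{LM} showed that the axisymmetric skyrmion is a local minimiser, and minimisers are known to be close to harmonic maps \cite{DM,BMS}. For the special potential $(1-m_3)^2$ they are explicit \cite{DM,BRS,IS}. The analogous symmetry question for the Ginzburg--Landau vortex is answered in \cite{Mi,CLWY,IN}.

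The closest work is the very recent preprint of Di Fratta, Muratov, Simon and Slastikov \cite{DMSS}. They describe symmetry and uniqueness of magnetic skyrmions as a difficult open problem and give a positive answer in their setting. We have seen only excerpts of that preprint, so we do not compare its hypotheses with ours, and we use nothing from it.

Our first result solves the minimisation problem without applied field, for every value of the coupling and every positive charge.

\begin{theorem}\label{thm:zero}
Let $h=0$, $\alpha>0$ and $\kappa_c=2\sqrt\alpha/\pi$.
\begin{enumerate}
\item[(i)] If $0<\kappa<\kappa_c$, there is a hedgehog $m_f$, with $f'<0$, such that
\begin{equation}\label{main}
 E(m)\ge Q(m)\,E(m_f)\qquad\text{whenever } m-e_3\in H^1 .
\end{equation}
Equality holds only for $m\equiv e_3$ and for the translates of $m_f$. These translates are therefore the only minimisers of charge one. For $N\ge2$ one has $\mathsf e_N=N\mathsf e_1$, and the infimum is not attained.
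\item[(ii)] Let $N\ge1$. If $\kappa=\kappa_c$, then $\mathsf e_N=0$ and it is not attained. If $\kappa>\kappa_c$, then $\mathsf e_N=-\infty$.
\end{enumerate}
\end{theorem}

No closeness to a harmonic map is involved. The statement about $N\ge2$ says that a cluster of skyrmions always costs more than the same number of isolated ones. With an applied field we obtain the following.

\begin{theorem}\label{thm:field}
Let $h>0$, $\alpha\ge0$ and $0<\kappa^2\le h+\alpha/12$. Then all the conclusions of Theorem~\ref{thm:zero}\,(i) hold.
\end{theorem}

In particular, the minimisers found in \cite{M} are axisymmetric and unique up to translations, throughout the range in which they were constructed.

Our starting point is the argument by which Krej\v{c}i\v{r}\'ik and Sannipoli \cite{KS} bound the magnetic $p$-Laplacian from below. They separate modulus and phase, test the curl of the phase gradient against a power of the modulus, integrate by parts and apply Young's inequality. Here $\Theta$ plays the role of the modulus, and the power is replaced by a weight which we are free to choose. A constant weight leads to bounds of Bogomolny type, as in \cite{M,DM,BRS}. We take the weight from the radial solution and add a divergence term, in the spirit of the entropies of Jin and Kohn \cite{JK}. The energy then becomes a multiple of the charge plus a sum of squares, provided that $|f'|$, $\sin f/r$ and the square root of the potential are the sides of a triangle at every radius. We deduce this property from the profile equation.

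We now turn to the baby Skyrme model, the planar version of Skyrme's theory of nucleons. After a rescaling, which moves all the couplings into the potential $W$, its energy is
\[
 \mathcal E(m)=\int_{\R^2}\big(|\nabla m|^2+J^2+W(\Theta)\big).
\]
We assume that $W\in C[0,\pi]\cap C^1(0,\pi)$, that $W(0)=0$, and that
\begin{equation}\label{hyp}
 W(t)>0,\qquad \frac{d}{dt}\,\frac{W(t)}{(1-\cos t)^4}<0\qquad\text{for } 0<t<\pi .
\end{equation}
This covers all positive multiples of the pion mass term $1-m_3$ \cite{PSZ}, of the two-vacuum potential $1-m_3^2$ \cite{We}, and of $(1-m_3)^s$ with $0<s<4$ \cite{HK}. The limiting case $s=4$ is explicitly solvable \cite{LPZ}. In these works the soliton of unit charge is taken, or found numerically, to be a hedgehog. The existence theory was started by Lin and Yang \cite{LY}. To our knowledge, symmetry of the minimisers has remained open outside the solvable case.

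\begin{theorem}\label{thm:baby}
Assume \eqref{hyp}. Then $\mathcal E$ attains its infimum on $\{m\in\mathcal M:Q(m)=1\}$, and every minimiser is a hedgehog up to a translation and a rotation of $m'$. If $W$ is non-decreasing, the profile $f$ is unique.
\end{theorem}

This time the weight is taken from the symmetric rearrangement of $\Theta$. The resulting inequality is a sphere-valued counterpart of the magnetic rearrangement of Erd\H{o}s \cite{Er}, in the one-sided form used by Wu and Zhang \cite{WZ}.

Section~\ref{sec:pre} introduces the polar decomposition and the weighted curl identity. Theorems~\ref{thm:zero} and~\ref{thm:field} are proved in Section~\ref{sec:chiral}, and Theorem~\ref{thm:baby} in Section~\ref{sec:baby}. Section~\ref{sec:open} lists the cases that we leave open.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and the polar decomposition}

We write $x^\perp=(-x_2,x_1)$. A prime on a scalar function is a derivative in the radius $r$, and a dot is a derivative in the angle $t$.

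Let $m\in\mathcal M$ and $\Omega_m=\{0<\Theta<\pi\}$. Outside $\Omega_m$ one has $\nabla m=0$ almost everywhere. On $\Omega_m$ we put
\[
 n=\frac{m'}{|m'|},\qquad V=\frac{m_1\nabla m_2-m_2\nabla m_1}{1-m_3^2}.
\]
Thus $V=\nabla\phi$ wherever $n=(\cos\phi,\sin\phi)$ with a regular phase $\phi$, but no phase is needed to define $V$. We expand in the frame $(n,n^\perp)$:
\[
 -\nabla\Theta=a_1n+a_2n^\perp,\qquad V\sin\Theta=b_1n+b_2n^\perp .
\]
Since $\partial_jn=V_jn^\perp$, the chain rule gives, almost everywhere on $\Omega_m$,
\begin{equation}\label{polar}
 |\nabla m|^2=a_1^2+a_2^2+b_1^2+b_2^2,\qquad J=a_1b_2-a_2b_1,\qquad m'\cdot\nabla m_3=a_1\sin^2\Theta,
\end{equation}
and, for $F\in C^1(0,\pi)$,
\begin{equation}\label{div}
 \dv\big(F(\Theta)n\big)=-\dot F(\Theta)\,a_1+\frac{F(\Theta)}{\sin\Theta}\,b_2 .
\end{equation}
To a radial profile $f$ we always associate
\[
 g=-f',\qquad d=\frac{\sin f}{r}.
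\]
For $m=m_f$ one has $a_1=g$, $b_2=d$ and $a_2=b_1=0$.

\subsection{The curl constraint}

The next lemma is the familiar degree formula. We derive it by testing $\curl V=0$ against a function of $\Theta$.

\begin{lemma}\label{lem:curl}
For $m\in\mathcal M$ and every bounded Borel function $\tau$ on $[0,\pi]$,
\[
 \int_{\R^2}\tau(\Theta)\,J=2\pi Q(m)\int_0^\pi\tau(t)\sin t\,dt .
\]
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(-1,1)$. The field $\psi(m_3)V$ is the pull-back under $m$ of a smooth one-form on $\R^3$. For bounded $H^1_{\rm loc}$ maps, the pull-back of one-forms commutes with the exterior derivative, as one sees by mollification. Hence
\[
 \curl\big(\psi(m_3)V\big)=\frac{d\psi}{ds}(m_3)\,J .
\]
The field is square integrable and vanishes outside a set of finite measure. So both the field and its curl are integrable, and the curl has integral zero. It follows that the image of the signed measure $J\,dx$ under $m_3$ is a constant multiple of Lebesgue measure on $(-1,1)$. This image has no mass at $\pm1$, and its total mass is $4\pi Q(m)$. The constant is therefore $2\pi Q(m)$.
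\end{proof}

\subsection{Symmetric rearrangement}

Let $0\le u\in H^1_{\rm loc}(\R^2)$ satisfy $\nabla u\in L^2$ and $|\{u>t\}|<\infty$ for all $t>0$, and let $u^*$ be its symmetric decreasing rearrangement. The P\'olya--Szeg\H{o} inequality states that $\int|\nabla u^*|^2\le\int|\nabla u|^2$. If equality holds and $\nabla u^*\ne0$ almost everywhere on $\{0<u^*<\operatorname{ess\,sup}u\}$, then $u$ is a translate of $u^*$. This is the theorem of Brothers and Ziemer \cite{BZ}; see also \cite{BF}. These facts are used only in Section~\ref{sec:baby}.

\section{Chiral magnets}\label{sec:chiral}

Throughout this section
\[
 W(t)=2h(1-\cos t)+\alpha\sin^2t,\qquad w=\sqrt W,\qquad \beta=\sqrt{h+\alpha}.
\]
Note that $w\in C^1[0,\pi]$, $\dot w(0)=\beta$ and $\beta\sin t\le w(t)\le\beta t$.

\subsection{An energy identity}

The quadratic form $q_\tau(x,y)=x^2+y^2+2\tau xy$ is positive definite when $|\tau|<1$.

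\begin{prop}\label{prop:identity}
Let $G,D,\tau\in C^1(0,\pi)$ with $|\tau|<1$, and put $F=(D+\tau G)\sin t$. Assume that
\begin{equation}\label{conditions}
 q_\tau(G,D)=W,\qquad \dot F=2\kappa\sin^2t-(G+\tau D).
\end{equation}
Then every $m$ with $m-e_3\in H^1$ satisfies
\begin{equation}\label{identity}
 E(m)=Q(m)\,\mathsf e+\int_{\Omega_m}\Big(q_\tau(a_1-G,\,b_2-D)+q_\tau(a_2,-b_1)\Big)+4h\,|\{\Theta=\pi\}|,
\end{equation}
where $G,D,\tau$ are evaluated at $\Theta$ and $\mathsf e=-4\pi\int_0^\pi\tau\sin t\,dt$.
\end{prop}

\begin{proof}
The first condition in \eqref{conditions} gives
\[
 q_\tau(a_1,b_2)+W=q_\tau(a_1-G,b_2-D)+2(G+\tau D)a_1+2(D+\tau G)b_2 .
\]
Combining this with \eqref{polar}, \eqref{div} and the second condition, we find on $\Omega_m$
\begin{equation}\label{pointwise}
\begin{split}
 &|\nabla m|^2-4\kappa\,m'\cdot\nabla m_3+W+2\tau J\\
 &\qquad=q_\tau(a_1-G,b_2-D)+q_\tau(a_2,-b_1)+2\dv\big(F(\Theta)n\big).
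\end{split}
\end{equation}
Since $W=(G+\tau D)^2+(1-\tau^2)D^2$, we have $|G+\tau D|\le w$, and likewise $|D+\tau G|\le w$. Therefore $|\dot F|+|F|/\sin t\le Ct$. So $F(\Theta)n$, extended by zero outside $\Omega_m$, is a Lipschitz function of $m$. It is bounded by $C\Theta^2$, and its gradient by $C\Theta|\nabla m|$. It thus belongs to $W^{1,1}(\R^2)$, and its divergence has integral zero.

It remains to integrate \eqref{pointwise}, to apply Lemma~\ref{lem:curl}, and to add the energy of the set $\{\Theta=\pi\}$, where the density is $W(\pi)=4h$.
\end{proof}

\subsection{The profile equation}

We shall obtain $G,D,\tau$ from a solution of the Euler--Lagrange equation for hedgehogs,
\begin{equation}\label{ode}
 f''+\frac{f'}r-\frac{\sin f\cos f}{r^2}+\frac{2\kappa\sin^2f}{r}-(h+\alpha\cos f)\sin f=0 .
\end{equation}
Where $0<f<\pi$, the substitution $\cot(f/2)=re^{\eta}$ turns \eqref{ode} into
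\begin{equation}\label{eta}
 \mathcal N[\eta]:=\eta''+\frac{1-2\cos f}{r}\,\eta'-\eta'^2\cos f-2\kappa d+h+\alpha\cos f=0,
\end{equation}
where
\[
 1+\cos f=\frac{2r^2e^{2\eta}}{1+r^2e^{2\eta}},\qquad d=\frac{2e^\eta}{1+r^2e^{2\eta}},\qquad g-d=\eta'\sin f .
\]
For $\gamma>0$ write $\eta=\log(\gamma/2)+\zeta$. Then \eqref{eta} says that $\zeta''+3\zeta'/r$ equals a smooth function of $r,\zeta,\zeta',\gamma,\kappa,h,\alpha$, including at $r=0$ and $\gamma=0$. The usual contraction argument gives a unique local $C^2$ solution with $\zeta(0)=\zeta'(0)=0$, depending continuously on the parameters.

Continuing it by \eqref{ode}, we obtain a solution $f_\gamma$ on $[0,\infty)$ with
\[
 f_\gamma(0)=\pi,\qquad g(0)=d(0)=\gamma .
\]
It is analytic for $r>0$. It depends continuously on $(\gamma,\kappa,h,\alpha)$ in $C^1_{\rm loc}[0,\infty)$, and $f_\gamma\to\pi$ in this sense as $\gamma\to0$.

Equation \eqref{ode} and the relation $d'=-(g\cos f+d)/r$ give
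\begin{gather}
 (g\pm d)'=-\frac{1\pm\cos f}{r}\,(g\pm d)+2\kappa d\sin f-\tfrac12\dot W(f),\label{uv}\\
 \big[r\,(g^2-d^2-W(f))\big]'=4\kappa g\sin^2f-\big(g^2-d^2+W(f)\big).\label{poho}
\end{gather}

\subsection{The triangle inequalities}

Along a solution we define
\[
 z_1=g+d-w(f),\qquad z_2=w(f)-g+d,\qquad z_3=w(f)+g-d .
\]

\begin{lemma}\label{lem:triangle}
Let $\gamma>0$ and $\gamma^2\ge h$. Suppose that $f=f_\gamma$ is positive and non-increasing on $[0,R)$, where either $R=\infty$ or $f(R)=0$. Then $z_1$, $z_3$ and $g$ are positive on $(0,R)$. If $R=\infty$, then also $z_2>0$ and $f(\infty)=0$.
\end{lemma}

\begin{proof}
Being analytic and non-constant, $f$ is strictly decreasing on $[0,R)$.

\medskip\noindent\textbf{The limit at infinity.}
Let $R=\infty$ and suppose that $t_\infty=f(\infty)>0$. By \eqref{ode},
\[
 (rf')'=r(h+\alpha\cos f)\sin f-2\kappa\sin^2f+O(1/r).
\]
If $h+\alpha\cos t_\infty>0$, then $rf'\to+\infty$, contradicting $f'\le0$. Otherwise $h+\alpha\cos f\le0$ everywhere, so $(rf')'\le-c<0$ for large $r$. Then $f'\le-c/2$ eventually, contradicting $f>0$. Hence $t_\infty=0$.

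\medskip\noindent\textbf{Three linear equations.}
From \eqref{uv} and $(w(f))'=-g\dot w(f)$ we obtain
\begin{equation}\label{linear}
 z_j'=k_jz_j+d\,S_j(f),\qquad j=1,2,3,
\end{equation}
with
\begin{align*}
 k_1&=\dot w(f)-\frac{1+\cos f}r, & S_1(t)&=2\kappa\sin t-\dot w-w\cot\tfrac t2,\\
 k_2&=\dot w(f)-\frac{1-\cos f}r, & S_2(t)&=w\tan\tfrac t2-\dot w-2\kappa\sin t,\\
 k_3&=-\dot w(f)-\frac{1-\cos f}r, & S_3(t)&=w\tan\tfrac t2-\dot w+2\kappa\sin t .
\end{align*}
Put $s=\sin(t/2)$, $c=\cos(t/2)$ and $\omega=\sqrt{h+\alpha c^2}$. Then $w=2s\omega$ and $\dot w=c\omega-\alpha s^2c/\omega$, whence
\[
 \frac{S_1}{c}=4\kappa s-3\omega+\frac{\alpha s^2}{\omega},\qquad
 \frac{S_2}{sc}+4\kappa=\frac{S_3}{sc}-4\kappa=\frac{2s\omega}{c^2}-\frac\omega s+\frac{\alpha s}{\omega}.
\]
Both right-hand sides are strictly increasing on $(0,\pi)$, because $s$ and $\omega/c^2$ increase while $\omega$ does not. As $t\to0$ they tend to $-3\beta$ and $-\infty$. So each $S_j$ is negative near $0$ and has at most one zero, beyond which it is positive.

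\medskip\noindent\textbf{Conclusion.}
Let $\Xi_j>0$ solve $\Xi_j'=-k_j\Xi_j$ on $(0,R)$. Since $f$ is strictly decreasing, \eqref{linear} shows that $\Xi_jz_j$ is strictly increasing on an initial interval, possibly empty, and strictly decreasing afterwards. It is therefore positive as soon as its limits at both ends are non-negative.

At $r=0$ each $\Xi_j$ has a finite limit, and
\[
 z_1(0)=2(\gamma-\sqrt h)\ge0,\qquad z_2(0)=z_3(0)=2\sqrt h\ge0 .
\]
If $R<\infty$, then $z_1(R)=z_3(R)=g(R)\ge0$. If $R=\infty$, then $z_3\ge(\beta-1/r)\sin f>0$ for large $r$. Moreover $k_1,k_2\to\beta$, so that $\Xi_1,\Xi_2\to0$. Since $g$ is integrable, $z_1$ and $z_2$ tend to zero along a sequence. Hence $\Xi_1z_1$ and $\Xi_2z_2$ tend to zero.

Finally, $2g=z_1+z_3>0$.
\end{proof}

\subsection{Existence of the profile}

\begin{prop}\label{prop:profile}
Assume either that $h=0$ and $\kappa<\kappa_c$, or that $h>0$ and $\kappa^2\le h+\alpha/12$. Then there is $\gamma>0$ with $\gamma^2\ge h$ such that $f_\gamma$ is positive and non-increasing on $[0,\infty)$.
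\end{prop}

\begin{proof}
Let $\mathcal O$ be the set of those $\gamma>0$ for which $f_\gamma$ has a first zero $R_\gamma$ and $f_\gamma'<0$ on $[0,R_\gamma]$. This set is open, and $R_\gamma$ is continuous on it. By uniqueness for \eqref{ode}, every zero of $f_\gamma$ is simple.

\medskip\noindent\textbf{Step 1: large $\gamma$ belong to $\mathcal O$.}
The change of variable $\xi=\gamma r$ replaces $(\gamma,\kappa,h,\alpha)$ by $(1,\kappa/\gamma,h/\gamma^2,\alpha/\gamma^2)$. So, as $\gamma\to\infty$, we have $\zeta\to0$ and $f_\gamma(\xi/\gamma)\to\varphi(\xi):=2\operatorname{arccot}(\xi/2)$ in $C^1$ on bounded $\xi$-intervals. By \eqref{uv}, the function $v(\xi)=(g-d)(\xi/\gamma)$ solves
\[
 \frac{dv}{d\xi}+\frac{1-\cos f}{\xi}\,v=\frac{2\kappa\sin^2f}{\xi}-\frac{\dot W(f)}{2\gamma},\qquad v(0)=0 .
\]
Using the integrating factor $\xi^2\exp\big(-\int_0^\xi(1+\cos f)\,d\xi/\xi\big)$, we can pass to the limit. Thus $v$ converges to the solution of the limiting problem, which is $\kappa(1+\cos\varphi)$.

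Fix $L$ so large that $t_0=\varphi(L)$ satisfies $\kappa(1+\cos t_0)>w(t_0)$ and $S_2<0$ on $(0,2t_0)$. For large $\gamma$ we have $g>0$ on $[0,L/\gamma]$, and at $r=L/\gamma$ we have $0<f<2t_0$ and $z_2<0$. By \eqref{linear}, $z_2$ stays negative while $0<f<2t_0$, and $z_2<0$ forces $g>0$. Hence
\begin{equation}\label{over}
 g-d>w(f)\qquad\text{for } r\ge L/\gamma,\text{ as long as } f>0 .
\end{equation}
By Lemma~\ref{lem:triangle}, $f$ cannot remain positive for all $r$. So $\gamma\in\mathcal O$.

\medskip\noindent\textbf{Step 2: if $h=0$, small $\gamma$ do not belong to $\mathcal O$.}
Let $\gamma\in\mathcal O$. We integrate \eqref{poho} over $(0,R_\gamma)$ and use $g^2+W\ge2gw$ and $\int_0^\pi w=2\sqrt\alpha$. This gives
\[
 0<R_\gamma\,g(R_\gamma)^2\le2\pi\kappa-4\sqrt\alpha+\int_0^\infty d^2\,dr .
\]
As $\gamma\to0$, we have $d\to0$ uniformly on bounded intervals, and $|d|\le1/r$. So the last integral tends to zero. Since $2\pi\kappa<4\sqrt\alpha$, small values of $\gamma$ are excluded.

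\medskip\noindent\textbf{Step 3: a barrier for $h>0$.}
With $x=\beta r$, define
\[
 \sigma=\frac{\sinh x}{x},\qquad P=\frac{x\coth x-1}{x^2},\qquad M=P+\frac{\sigma\cosh x+\sigma^2+6}{4},
\]
and let $\bar\eta=\log(\frac12\sqrt h\,\sigma)$. Substitution in \eqref{eta} gives
\begin{equation}\label{barrier}
 (1+r^2e^{2\bar\eta})\,\mathcal N[\bar\eta]=\alpha P+hM-2\kappa\sqrt h\,\sigma .
\end{equation}
We claim that this is positive for all $r\ge0$.

Put $\delta=\sigma-1$. Comparing power series, we have $\delta\ge x^2/6$ and $\cosh x\ge1+3\delta$. Therefore
\[
 P=\frac{\cosh x-\sigma}{x^2\sigma}\ge\frac1{3\sigma},\qquad M-2\sigma\ge P+\delta^2-\frac\delta2 .
\]
The last expression is positive for $\delta\ge\frac12$, and it is at least $\frac29-\frac1{16}$ for $\delta\le\frac12$. So $M>2\sigma$.

Next, $\sigma\le e^{x^2/6}$ gives $\sigma^{-2}\ge1-x^2/3$, that is, $\coth^2x-x^{-2}\ge\frac23$. Hence
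\[
 PM\ge\tfrac14P\sigma^2(x\coth x+1)=\tfrac14\sigma^2(\coth^2x-x^{-2})\ge\tfrac16\sigma^2 .
\]
Altogether $(\alpha P+hM)^2>4h\sigma^2(h+\alpha/12)\ge4h\kappa^2\sigma^2$, which proves the claim.

\medskip\noindent\textbf{Step 4: if $h>0$, then $[\sqrt h,\infty)$ is not contained in $\mathcal O$.}
Suppose that it is. Let $\eta_\gamma$ correspond to $f_\gamma$, and let $\bar f>0$ correspond to $\bar\eta$. Consider
\[
 I=\{\gamma>\sqrt h:\ f_\gamma<\bar f\text{ on }(0,R_\gamma]\}.
\]
On $(0,R_\gamma)$, the inequality $f_\gamma<\bar f$ is equivalent to $\eta_\gamma>\bar\eta$.

Large $\gamma$ belong to $I$. Indeed, $\eta_\gamma=\log(\gamma/2)+o(1)>\bar\eta$ on $[0,L/\gamma]$. Beyond this interval, \eqref{over} gives $\eta_\gamma'>w(f)/\sin f\ge\beta>\bar\eta'$.

The set $I$ is open, by continuous dependence and because $\eta_\gamma(0)>\bar\eta(0)$. It is also closed in $(\sqrt h,\infty)$. For if $\eta_\gamma\ge\bar\eta$ with equality at a point of $(0,R_\gamma)$, then $\mathcal N[\bar\eta]\le\mathcal N[\eta_\gamma]=0$ at that point, contrary to Step~3.

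So $I=(\sqrt h,\infty)$. In the limit $\gamma=\sqrt h$ we obtain $\eta_\gamma\ge\bar\eta$ near the origin, where both functions have the same value and zero derivative. Hence $\eta_\gamma''(0)\ge\bar\eta''(0)$. But at $r=0$ both functions satisfy $\mathcal N[\eta]=4\eta''(0)-2\kappa\sqrt h+h-\alpha$. So $\mathcal N[\bar\eta](0)\le0$, again contrary to Step~3.

\medskip\noindent\textbf{Step 5: conclusion.}
Let $\gamma_*=\sup\{\gamma>0:\gamma\notin\mathcal O\}$. By the previous steps, $0<\gamma_*<\infty$ and $\gamma_*^2\ge h$. Since $\mathcal O$ is open, $\gamma_*\notin\mathcal O$. Letting $\gamma\downarrow\gamma_*$, we see that $f_{\gamma_*}$ is non-increasing as long as it is positive. If it had a zero, Lemma~\ref{lem:triangle} would give $\gamma_*\in\mathcal O$. So it has none.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}\,(i) and Theorem~\ref{thm:field}}

Let $f$ be the solution given by Proposition~\ref{prop:profile}. By Lemma~\ref{lem:triangle}, it is a diffeomorphism of $(0,\infty)$ onto $(0,\pi)$, and
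\begin{equation}\label{triangle}
 |g-d|<w(f)<g+d .
\end{equation}
In particular $(\beta-1/r)\sin f<g<(\beta+1/r)f$. So $f$, $g$ and $d$ are bounded and decay exponentially, and $m_f-e_3\in H^1$.

\medskip\noindent\textbf{The inequality.}
Let $r(t)$ be the inverse of $f$, and define
\[
 G(t)=g(r(t)),\qquad D(t)=\frac{\sin t}{r(t)},\qquad \tau=\frac{W-G^2-D^2}{2GD}.
\]
Then $q_\tau(G,D)=W$, and \eqref{triangle} says precisely that $|\tau|<1$. Furthermore,
\[
 F=-\frac{r(t)}2\,(G^2-D^2-W),\qquad G+\tau D=\frac{G^2-D^2+W}{2G}.
\]
Since $\dot r=-1/G$, the second condition in \eqref{conditions} is \eqref{poho} divided by $2g$. Proposition~\ref{prop:identity} therefore applies. Taking $m=m_f$ in \eqref{identity} gives $\mathsf e=E(m_f)$, and \eqref{main} follows.

\medskip\noindent\textbf{The equality case.}
Suppose that equality holds in \eqref{main}. By \eqref{identity}, almost everywhere on $\Omega_m$,
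\[
 \nabla\Theta=-G(\Theta)\,n,\qquad V=\frac{n^\perp}{r(\Theta)} .
\]
Then $\nabla m$ is bounded, so $m$ is Lipschitz and $\Omega_m$ is open. If $\Omega_m$ is empty, then $m\equiv e_3$.

Otherwise let $U$ be a component of $\Omega_m$. On $U$ the map $r(\Theta)n$ has differential $n\otimes n+n^\perp\otimes n^\perp$, which is the identity. So $r(\Theta)n=x-x_0$ for some $x_0$, that is, $m(x)=m_f(x-x_0)$ on $U$. At a boundary point of $U$ the value of $m$ is a pole, whereas $m_f(x-x_0)$ is a pole only for $x=x_0$. Hence $U=\R^2\setminus\{x_0\}$, and $m$ is a translate of $m_f$.

\medskip\noindent\textbf{Higher charges.}
Multiplying a profile by a cut-off at a large radius changes the energy arbitrarily little. Placing $N$ such truncated hedgehogs on disjoint discs shows that
\begin{equation}\label{glue}
 \mathsf e_N\le N\,E(m_{\tilde f})\qquad\text{for every hedgehog with } m_{\tilde f}-e_3\in H^1 .
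\end{equation}
Together with \eqref{main}, this gives $\mathsf e_N=N\mathsf e_1$. The equality case excludes minimisers for $N\ge2$. \qed

\subsection{Sharpness of the range, proof of Theorem~\ref{thm:zero}\,(ii)}

By scaling we may take $\alpha=1$. For large $R$, define $f$ by $\cot(f/2)=2e^{-R}\sinh r$. The disc $r<R/2$ carries exponentially small energy. Outside it, both $g$ and $\sin f$ equal $(1+O(e^{-R}))\operatorname{sech}(r-R)$. Since $\operatorname{sech}$ is even, $\int\operatorname{sech}^2=2$ and $\int\operatorname{sech}^3=\pi/2$, we obtain
\[
 E(m_f)=2\pi R\,(4-2\pi\kappa)+O(1/R).
\]
The bound \eqref{glue} holds for every $\kappa$. It gives $\mathsf e_N=-\infty$ for $\kappa>2/\pi$, and $\mathsf e_N\le0$ for $\kappa=2/\pi$.

For $\kappa=2/\pi$ we apply Proposition~\ref{prop:identity} with
\[
 G=\sin t,\qquad D=0,\qquad F(t)=\int_0^t\Big(\frac4\pi\sin^2s-\sin s\Big)ds,\qquad \tau=\frac{F}{\sin^2t}.
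\]
The conditions \eqref{conditions} are immediate. We have $F(\pi/2)=0$ and $F(\pi-t)=-F(t)$. On $(0,\pi/2)$ the integrand changes sign once, from negative to positive, so
\[
 0>F>-(1-\cos t)\ge-\sin^2t .
\]
Thus $|\tau|<1$ and $\mathsf e=0$, and \eqref{identity} gives $E\ge0$. If $E(m)=0$, then $a_2=b_1=b_2=0$, so that $J=0$ and $Q(m)=0$. \qed

\section{The baby Skyrme model}\label{sec:baby}

From now on $W$ is any potential satisfying \eqref{hyp}. Let $\mathcal F$ be the set of non-increasing, locally absolutely continuous functions $f:(0,\infty)\to[0,\pi]$ with $f(0+)=\pi$ and $f(\infty)=0$. For such $f$ we have $\int_{\R^2}gd=4\pi$. We introduce the reduced energy
\[
 \widetilde{\mathcal E}(f)=8\pi+\int_{\R^2}\Big((g-d)_+^2+g^2d^2+W(f)\Big).
\]
It coincides with $\mathcal E(m_f)$ whenever $g\ge d$ almost everywhere.

\subsection{A rearrangement inequality}

\begin{prop}\label{prop:rearr}
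Let $m\in\mathcal M$ with $Q(m)=1$, and write $\Theta^*=f(|x|)$. Then $f\in\mathcal F$ and $\mathcal E(m)\ge\widetilde{\mathcal E}(f)$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:curl} shows that $\operatorname{ess\,sup}\Theta=\pi$. Together with the P\'olya--Szeg\H{o} inequality, this gives $f\in\mathcal F$.

By absolute continuity, the values of $f$ at the points where $f'$ vanishes or does not exist lie in a Borel null set $Z$. We include $0$ and $\pi$ in $Z$. Each $t\notin Z$ has a single preimage, and we put
\[
 \tau(t)=\min\{1,d/g\},\qquad j(t)=gd,
\]
with $g$ and $d$ evaluated at that preimage. On $Z$ we put $\tau=j=0$. Then $j(f)=gd$ for almost every $r$.

By \eqref{polar}, Young's inequality with its remainder reads
\begin{equation}\label{young}
 |\nabla m|^2=(1-\tau^2)|\nabla\Theta|^2+2\tau J+(b_2-\tau a_1)^2+(b_1+\tau a_2)^2,\qquad\tau=\tau(\Theta).
\end{equation}
The first term is $|\nabla\Psi(\Theta)|^2$, where $\Psi(t)=\int_0^t\sqrt{1-\tau^2}$. We apply the P\'olya--Szeg\H{o} inequality to it, and Lemma~\ref{lem:curl} to the second term. This yields
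\begin{equation}\label{dirichlet}
 \int|\nabla m|^2\ge\int\Big((1-\tau(f)^2)g^2+2\tau(f)gd\Big)=8\pi+\int(g-d)_+^2 .
\end{equation}

For the quartic term, let $j_k=\min\{j,k\}\mathbf 1_{(1/k,\pi)}$. By Lemma~\ref{lem:curl} and equimeasurability,
\[
 \int J^2\ge\int\big(2j_k(\Theta)J-j_k(\Theta)^2\big)=\int\big(2j_k(f)\,gd-j_k(f)^2\big)\ge\int j_k(f)^2 .
\]
As $k\to\infty$, the right-hand side tends to $\int g^2d^2$. Finally, $\int W(\Theta)=\int W(f)$.
\end{proof}

\subsection{The reduced problem}

\begin{prop}\label{prop:reduced}
The functional $\widetilde{\mathcal E}$ attains its infimum on $\mathcal F$. Every minimiser is of class $C^1$ and satisfies $g>d$ on the interval $\{0<f<\pi\}$.
\end{prop}

\begin{proof}
\textbf{Existence.}
The profile $(\pi-r)_+$ has finite energy. Since $g^2\le2(g-d)_+^2+2gd$, the integral $\int_{\R^2}g^2$ is bounded along a minimising sequence. The Cauchy--Schwarz inequality then gives the uniform bounds
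\[
 1+\cos f(r)=\int_0^rgd\,s\,ds\le Cr,\qquad
 r\int_0^{f(r)}\sqrt W\,dt\le\int_r^\infty g\sqrt{W(f)}\,s\,ds\le C .
\]
A subsequence converges locally uniformly and weakly in $H^1_{\rm loc}(0,\infty)$. By these bounds, its limit lies in $\mathcal F$. The integrand is non-negative and convex in $g$, so the limit is a minimiser.

\medskip\noindent\textbf{Inner variations.}
Let $f$ be any minimiser, and let $\mathcal L=(g-d)_+^2+g^2d^2+W$. For $\chi\in C_c^\infty(0,\infty)$ and small $\varepsilon$, composing $f$ with the inverse of $r\mapsto r+\varepsilon\chi(r)$ keeps it in $\mathcal F$. Differentiating the energy at $\varepsilon=0$ gives
\[
 \int_0^\infty\Big((\mathcal L-g\,\partial_g\mathcal L)\,r\chi'+(\mathcal L-d\,\partial_d\mathcal L)\,\chi\Big)dr=0 .
\]
In other words, in the sense of distributions,
\begin{equation}\label{pressure}
 p:=(g^2-d^2)_++g^2d^2-W(f)\qquad\text{satisfies}\qquad rp'=-2(g^2-d^2)_+ .
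\end{equation}
So $p$ has a continuous non-increasing representative. Since it is integrable over $\R^2$, it is non-negative.

Write $\{0<f<\pi\}=(r_0,r_1)$. On this interval, the relation $(g^2-d^2)_++g^2d^2=W(f)+p>0$ determines $g$ as a positive continuous function. Hence $f$ and $p$ are of class $C^1$ there.

\medskip\noindent\textbf{The inequality $g>d$.}
On $(r_0,r_1)$ consider
\[
 \Lambda=\frac{W(f)+p}{d^4}=\frac{W(f)+p}{(1-\cos f)^4}\;e^{-4\eta},\qquad\text{where } \cot(f/2)=re^\eta .
\]
By \eqref{pressure}, $\Lambda-1$ has the sign of $g-d$. At a point where $\Lambda\le1$ we therefore have $p'=0$ and $\eta'=(g-d)/\sin f\le0$. Since $f'<0$ and $p\ge0$, hypothesis \eqref{hyp} shows that $\Lambda'>0$ at every such point.

Suppose that $\Lambda\le1$ at some point. Then $\Lambda<1$ and $\Lambda'>0$ everywhere to the left of it. So on some interval $(r_0,r_2)$ the function $p$ is constant and $g/d=\sqrt\Lambda\le c$, with $0<c<1$. The last inequality reads
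\[
 \big(\log\cot(f/2)\big)'\le c/r .
\]
Since $f(r_0+)=\pi$, this forces $r_0=0$ and $1+\cos f\ge c_1r^{2c}$ for small $r$, with $c_1>0$. On the other hand, $gd=\sqrt{W(f)+p}$ is bounded on $(0,r_2)$, so that $1+\cos f\le Cr^2$. This contradiction shows that $\Lambda>1$ everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:baby}}

\textbf{Existence.}
Let $f$ minimise $\widetilde{\mathcal E}$. By Proposition~\ref{prop:reduced}, $d\le g$ almost everywhere. Hence $m_f\in\mathcal M$ and $\mathcal E(m_f)=\widetilde{\mathcal E}(f)$. By Proposition~\ref{prop:rearr}, $m_f$ is a minimiser of charge one.

\medskip\noindent\textbf{Symmetry.}
Let $m$ be any minimiser, and write $\Theta^*=f(|x|)$. Then $f$ minimises $\widetilde{\mathcal E}$, and equality holds in \eqref{dirichlet}. By Proposition~\ref{prop:reduced}, we may take $Z=\{0,\pi\}$, and $\tau=d/g<1$ on $(0,\pi)$. So $\Psi$ is strictly increasing, and $\nabla\Psi(\Theta^*)\ne0$ on $\{0<\Theta^*<\pi\}$. The Brothers--Ziemer theorem, applied to $\Psi(\Theta)$, shows that $\Theta=f(|x|)$ after a translation.

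The two squares in \eqref{young} vanish as well. This means that $V\sin\Theta=-\tau(\nabla\Theta)^\perp$, that is, $V=x^\perp/|x|^2$ on the connected set $\{r_0<|x|<r_1\}$. Hence $n$ differs from $x/|x|$ by a constant rotation.

\medskip\noindent\textbf{Uniqueness.}
Let $r(t)$ be the inverse of a minimising profile on $(0,\pi)$, and let $X=\log r$, so that $\dot X<0$. If $W$ is non-decreasing, a change of variables and the layer cake formula give
\[
 \mathcal E(m_f)=2\pi\int_0^\pi\bigg(\frac1{|\dot X|}+|\dot X|\sin^2t+\frac{e^{-2X}}{|\dot X|}\sin^2t+\frac12\dot W(t)\,e^{2X}\bigg)dt .
\]
The integrand is strictly convex in $(X,\dot X)\in\R\times(-\infty,0)$. The mean of two such functions $X$ again comes from a profile in $\mathcal F$. So two different minimising profiles would produce a hedgehog of smaller energy. \qed

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item We do not claim that the range in Theorem~\ref{thm:field} is optimal. The proof applies whenever \eqref{ode} has a positive decreasing solution with $f'(0)^2\ge h$, and \eqref{triangle} fails near the origin otherwise. Does the conclusion hold for $h>0$ up to the value $\kappa=\frac1\pi\int_0^\pi w\,dt$, at which straight domain walls have zero energy?

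\item For negative charges, \eqref{main} is only a lower bound. We do not determine $\mathsf e_N$ in that case.

\item The energy \eqref{energy} contains no non-local stray field terms. Can they be included without a smallness assumption?

\item The proof of Theorem~\ref{thm:baby} does not apply to the potentials $(1-m_3)^s$ with $s>4$, nor to the Skyrme model in three dimensions. For the two-vacuum potential, it leaves open the uniqueness of the profile.
\end{enumerate}

\end{document}
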